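# The sharp singularity rate of random symmetric matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniformly random symmetric $n\times n$ matrix with entries $\pm1$ is singular with probability $(1/2+o(1))^n$. For every fixed $p\ne1/2$, we also determine the singularity probability of the adjacency matrix of $G(n,p)$, with exponentially small relative error. The best previous upper bounds were of the form $e^{-cn}$ for an unspecified $c>0$.

## 1. Introduction

Let $M_n$ be uniformly distributed on the symmetric $n\times n$ matrices with entries $\pm1$. Its first two rows are equal with probability $2^{-n}$. A well-known conjecture says that this gives the correct exponential rate of singularity, and more precisely that $\mathbb P(\det M_n=0)=\Theta(n^22^{-n})$; see [CMMM].

**Previous results.** Costello, Tao and Vu [CTV] proved that the probability tends to zero. Improvements by Nguyen [N], Vershynin [V], Ferber and Jain [FJ], Campos, Mattos, Morris and Morrison [CMMM], and others led to the bound $e^{-cn}$ of Campos, Jenssen, Michelen and Sahasrabudhe [CJMS]. Recently, Liang, Yu and Yu [LYY] proved exponential bounds for general entry distributions. These include $2e^{-c_pn}$ for the adjacency matrix of $G(n,p)$, where the case $p=1/2$ is due to Han (see [LYY]). None of these results identifies the rate.

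For matrices with all entries independent, Tikhomirov [Ti] found the sharp rate. Exact asymptotics were obtained by Jain, Sah and Sawhney [JSS] for biased entries and by Hu, Song and Wu [HSW] for uniform entries.

**New results.** We prove the symmetric analogues of Tikhomirov's singularity theorem and of the Bernoulli case of the Jain–Sah–Sawhney theorem.

Fix $p\in(0,1)$. A *Bernoulli symmetric matrix* is a symmetric $0/1$ matrix with an arbitrary fixed diagonal, whose entries above the diagonal are independent and equal to $1$ with probability $p$. Put
$$\gamma_1=p^p(1-p)^{1-p},\qquad \gamma_2=\frac{1+|1-2p|^3}{2},\qquad \gamma=\max(\gamma_1,\gamma_2).$$

**Theorem 1.1.** *For an $n\times n$ Bernoulli symmetric matrix $A$, uniformly in the diagonal,*
$$\mathbb P(A\text{ is singular, but has no zero row and no two equal rows})\le(\gamma+o(1))^n .$$

**Corollary 1.2.**

1. $\mathbb P(\det M_n=0)=(1/2+o(1))^n$. *The same holds for the adjacency matrix of $G(n,1/2)$.*
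2. *Fix $p\neq1/2$ and put $\rho=p^2+(1-p)^2$. For some $c>0$, the adjacency matrix of $G(n,p)$ is singular with probability*
$$n(1-p)^{n-1}+\binom n2(1-p)\rho^{\,n-2}+O(e^{-cn}\rho^n).$$

We do not obtain the conjectured polynomial factor $n^2$ when $p=1/2$.

**Method.** Deleting a suitable row and column from a symmetric integer matrix of corank one leaves an invertible matrix $C$. The deleted column $v$ satisfies $v^TC^{-1}v\in\mathbb Z$. The usual way to linearise such a quadratic condition is decoupling, which loses a constant factor in the exponent. We instead show that only $e^{o(n)}$ relevant vectors $v$ satisfy it. There are three steps.

- Arithmetic places these vectors in $e^{o(n)}$ affine subspaces of very large height (Section 7).
- An affine subspace with exponentially many $0/1$ points contains a translate of a large subspace of small height. Subspaces of small height can be approximated by members of a family of size $e^{o(n^2)}$ (Sections 2 and 4).
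- For each member of this family, the two height conditions are incompatible except with probability $e^{-cn^2}$ (Sections 5 and 6).

The third step adapts the two-round exposure of Ferber, Sah, Sawhney and Zhu [FSSZ]. In their work on sparse recovery, a first round leaves a small rank defect. A reserved second round then removes it, with a failure probability small enough for a very large union bound. We use this scheme with rank replaced by the size of a generalised arithmetic progression, grown greedily as in Tao and Vu [TV].

**Conventions.** Throughout, $n$ is sufficiently large, logarithms are natural, and constants may depend on $p$. Unmarked norms are Euclidean or operator norms. We write $\mu$ for the product Bernoulli($p$) measure in any dimension, and $\alpha=\max(p,1-p)$. The letter $\ell$ denotes a prime and $\nu_\ell$ its valuation. The matrix $C$ is always an $n\times n$ Bernoulli symmetric matrix, so $\|C\|\le n$. An event holds *with overwhelming probability* if it fails with probability $e^{-\omega(n)}$, uniformly in the diagonal.

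## 2. Lattices and heights

The determinant of a lattice is its covolume in its span. A subspace $U\subseteq\mathbb R^n$ is *rational* if it is spanned by integer vectors. Its *height* is
$$h(U)=\log\det U_{\mathbb Z},\qquad U_{\mathbb Z}=U\cap\mathbb Z^n,$$
with $h(0)=0$. Heights are nonnegative, and only finitely many subspaces have height below a given bound. A subspace spanned by $m$ integer vectors of length at most $B\ge1$ has height at most $m\log B$.

For rational $T\subseteq U$, let $U_{\mathbb Z}/T$ denote the orthogonal projection of $U_{\mathbb Z}$ onto $T^\perp$. It is a lattice of determinant $e^{h(U)-h(T)}$. We use the standard relations [Sc, Chapter I]
$$h(U^\perp)=h(U),\qquad h(U+U')+h(U\cap U')\le h(U)+h(U'). \tag{1}$$

We also use three classical facts about a lattice $\Gamma$ of rank $k$ with successive minima $\sigma_1\le\dots\le\sigma_k$ (see [Ca, Ban]):

- $\sigma_1\cdots\sigma_k\le k^{k/2}\det\Gamma$ (Minkowski's second theorem).
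- $\sigma_k(\Gamma)\,\sigma_1(\Gamma^*)\le k$, where $\Gamma^*$ is the dual lattice (transference).
- $\Gamma$ has a basis of vectors of length at most $k\sigma_k$.

**Lemma 2.1.** *Let $R$ be an integer matrix with $\|R\|\le B$, where $B\geq 1$. Let $T\subseteq U$ be rational subspaces with $U\cap\ker R\subseteq T$. Then*
$$h(T)+h(RU)\le h(U)+h(RT)+\dim(RU)\log B .$$
*In particular, $h(RU)\le h(U)+\dim(RU)\log B$ for every rational $U$.*

*Proof.* The matrix $R$ induces an isomorphism $U/T\to RU/RT$ of norm at most $B$. It maps $U_{\mathbb Z}/T$ into $(RU)_{\mathbb Z}/RT$. Comparing determinants gives the first claim. For the second, take $T=U\cap\ker R$. ∎

Our main external input is the reverse Minkowski theorem.

**Theorem 2.2** (Regev and Stephens-Davidowitz [RS]). *Let $\Gamma$ be a lattice of rank at most $n$, all of whose sublattices, of every rank, have determinant at least $1$. Then $\sum_{y\in\Gamma}e^{-\pi t^2\|y\|^2}\le3/2$, where $t=10(\log n+2)$.*

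By rescaling, if every sublattice $\Gamma'\subseteq\Gamma$ has $\det\Gamma'\ge s^{\operatorname{rank}\Gamma'}$, then
$$\#\{y\in\Gamma:\|y\|\le R\}\le2\exp(\pi t^2R^2/s^2). \tag{2}$$

**Lemma 2.3.** *Let $\Gamma$ have rank at most $n$, and let $s>0$. There is a subspace $D$ spanned by vectors of $\Gamma$, with $\det(\Gamma\cap D)\le s^{\dim D}$, such that for every $R$ the vectors of $\Gamma$ of length at most $R$ lie in at most $2\exp(\pi t^2R^2/s^2)$ cosets of $D$.*

*Proof.* Choose $D$ to minimise $\det(\Gamma\cap D)/s^{\dim D}$. Comparison with $D=0$ gives the determinant bound. By minimality, every rank $j$ sublattice of the projection of $\Gamma$ onto $D^\perp$ has determinant at least $s^j$. Apply (2) to this projection. ∎

From now on put
$$L=2n\log\log n .$$

**Lemma 2.4.** *Fix $\varepsilon>0$. If a coset of a rational subspace $U$ contains at least $e^{\varepsilon n}$ points of $\{0,1\}^n$, then $U$ contains a rational subspace $W$ with $\dim W\ge\varepsilon n$ and $h(W)\le L$.*

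*Proof.* Subtracting one of the points from all of them gives vectors of $U_{\mathbb Z}$ of length at most $\sqrt n$. Apply Lemma 2.3 to $U_{\mathbb Z}$ with $s=\log^2n$, and call the resulting subspace $W$. Then $h(W)\le L$, and the points lie in $\exp(O(n/\log^2n))$ cosets of $W$. Some coset therefore contains at least $2^{\varepsilon n}$ of them. A coset of $W$ contains at most $2^{\dim W}$ points of the cube, so $\dim W\ge\varepsilon n$. ∎

## 3. Three preliminary estimates

The first estimate uses the row-and-column exposure of [CTV].

**Lemma 3.1.** *Over any field, for any fixed $n\times n$ matrix $B$ and integer $m\ge1$,*
$$\mathbb P(\operatorname{corank}(C+B)\ge2m)\le(2n\alpha^m)^m .$$
*With overwhelming probability, $C$ has corank at most $n^{3/4}$ over $\mathbb Q$ and over every $\mathbb F_\ell$ simultaneously.*

*Proof.* An affine subspace of codimension $k$ has $\mu$-measure at most $\alpha^k$, since on it some $k$ coordinates are determined by the others.

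Let $k_j$ be the corank of the leading $j\times j$ submatrix of $C+B$. Then $k_0=0$ and $k_{j+1}\le k_j+1$. Condition on this submatrix. The next column, restricted to its first $j$ entries, lies in the column space with probability at most $\alpha^{k_j}$. The same holds for the next row and the row space. If neither event occurs, the rank increases by two. Hence $k_{j+1}>k_j$ has conditional probability at most $2\alpha^{k_j}$.

If $k_n\ge2m$, there are $m$ indices $j$ with $m\le k_j<k_{j+1}$. A union bound over these indices gives the first claim.

For the second, take $m=\lfloor n^{3/4}/2\rfloor$ and sum over $\mathbb Q$ and all $\ell\le n!$. For $\ell>n!$, the rank modulo $\ell$ equals the rational rank. ∎

**Lemma 3.2.** *With overwhelming probability, $C$ has $O(n/\log^2n)$ eigenvalues in $[-n^{2/5},n^{2/5}]$.*

*Proof.* We follow the concentration argument of [GZ]. Let $H$ be symmetric with $H_{ij}=C_{ij}-p$ for $i\ne j$, and with independent centred Bernoulli($p$) diagonal entries. Then $C-H$ is a rank one matrix plus a matrix of norm at most $1$. Put $w=\log^{-2}n$. By interlacing and Weyl's inequality, it suffices to show that $H/\sqrt n$ has $O(wn)$ eigenvalues in $[-w,w]$.

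Their number is at most $\operatorname{tr}f(H/\sqrt n)$, where
$$f(x)=\max(0,2-|x|/w)=\frac{|x+2w|+|x-2w|-2|x|}{2w}.$$
By Bai's theorem [Bai], the expected spectral distribution of $H/\sqrt n$ is within Kolmogorov distance $O(n^{-1/4})$ of the semicircle law of variance $p(1-p)$. Thus $\mathbb E\operatorname{tr}f(H/\sqrt n)=O(wn)$.

For each real $a$, the trace norm of $H/\sqrt n-aI$ is a convex, $\sqrt2$-Lipschitz function of the independent bounded entries of $H$. By Talagrand's inequality [Ta], it deviates from its mean by more than $u$ with probability $O(e^{-cu^2})$. Take $u=w^2n$ and $a\in\{0,\pm2w\}$. This gives $\operatorname{tr}f(H/\sqrt n)=O(wn)$, except with probability $O(e^{-cn^2/\log^8n})$. ∎

In the next lemma we treat all primes at once by restricting to the divisors of an exposed minor, an idea used by Nguyen and Wood [NW].

**Lemma 3.3.** *For every $\varepsilon>0$ there is $\beta\in(0,1)$ with the following property. The probability that, over some $\mathbb F_\ell$, the matrix $C$ has a minimal dependent set of $s$ columns with $3\le s\le\beta n$ is at most $e^{\varepsilon n}\gamma_2^n$.*

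*Proof.* Over any field, a vector $z$ with at least three nonzero coordinates satisfies
$$\mu\{v:z\cdot v=0\}\le\gamma_2. \tag{3}$$
To see this, condition on all coordinates of $v$ except three in the support of $z$. The solutions form an independent set in the graph of the $3$-cube. The maximal independent sets are the two parity classes and the four antipodal pairs. With $u=|1-2p|$, their measures are $(1\pm u^3)/2$, $(1+3u^2)/4$ and $(1-u^2)/4$. All are at most $\gamma_2$, since $1-3u^2+2u^3=(1-u)^2(1+2u)\ge0$.

Let $S$ be a minimal dependent set of size $s$ over $\mathbb F_\ell$, and let $B$ be the corresponding $n\times s$ submatrix. Choose $s-1$ rows of $B$ that are independent modulo $\ell$. Their signed maximal minors form an integer vector $z$ that spans the kernel of $B$ modulo $\ell$. By minimality, no coordinate of $z$ is divisible by $\ell$. Either $Bz=0$ over $\mathbb Q$, or one further row has a nonzero inner product with $z$. That inner product is divisible by $\ell$ and is at most $s!$ in absolute value, so it has at most $s$ distinct prime factors.

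Fix $S$ and the indices of these at most $s$ rows. Expose these rows of $B$, and also the rows of $B$ indexed by $S$. This determines $z$ and a list of at most $s+1$ fields. Over one of these fields, $z$ has full support and is orthogonal to all remaining rows. There are at least $n-2s$ remaining rows, and they are independent. By (3), the probability in question is at most
$$\sum_{3\le s\le\beta n}\binom ns\binom n{s-1}\,n(s+1)\,\gamma_2^{\,n-2s}.$$
This is at most $e^{\varepsilon n}\gamma_2^n$ when $\beta$ is small. ∎

## 4. Containers for subspaces of small height

There are too many subspaces of height at most $L$ for a union bound. We show that, up to errors of dimension $o(n)$, a family of size $e^{o(n^2)}$ suffices. Fix $\varepsilon\in(0,1)$ and put
$$\lambda=\tfrac1{10}\log n,\qquad d=\frac L\lambda=\frac{20n\log\log n}{\log n},\qquad r=\lceil\varepsilon n/2\rceil .$$
A *frame* is an integer $n\times r$ matrix of rank $r$ whose entries have absolute value at most $n^{4/\varepsilon}$.

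**Proposition 4.1.** *There is a family $\mathcal F$ of at most $e^{o(n^2)}$ frames with the following property. For every rational $W\subseteq\mathbb R^n$ with $\dim W\ge\varepsilon n$ and $h(W)\le L$, some $F\in\mathcal F$ satisfies $\dim(F^TW^\perp)\le d$.*

*Proof.* **Step 1: a small subspace of $W$.** For $J\subseteq[n]$, let $W_J=W\cap\mathbb R^J$, where $\mathbb R^J$ is the coordinate subspace. As in Stuhler's canonical filtration [St], consider the minimisers of
$$\varphi(Y)=h(Y)-\lambda\dim Y$$
over rational $Y\subseteq W_J$. Suppose $J\subseteq J'$, and let $Y,Y'$ be minimisers for $J,J'$ respectively. By (1),
$$\varphi(Y+Y')\le\varphi(Y')+\varphi(Y)-\varphi(Y\cap Y')\le\varphi(Y'),$$
so $Y+Y'$ is a minimiser for $J'$. It follows that each $J$ has a unique largest minimiser $Y(J)$, and that $Y(J)\subseteq Y(J')$ when $J\subseteq J'$.

Set $k(J)=\dim W_J-\dim Y(J)$ and
$$\Phi(J)=h(Y(J))+\lambda k(J)=\min_{Y\subseteq W_J}\big[h(Y)+\lambda(\dim W_J-\dim Y)\big].$$
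Intersecting with a coordinate subspace does not increase height, by (1). Hence $0\le\Phi(J)\le h(W_J)\le L$. The function $\Phi$ is also nondecreasing. Indeed, for $J\subseteq J'$, the space $Y(J')\cap\mathbb R^J$ has height at most $h(Y(J'))$ and codimension at most $k(J')$ in $W_J$.

Choose $J_0$ with $W\oplus\mathbb R^{J_0}=\mathbb R^n$. For $J\supseteq J_0$ we have $\dim W_J=|J\setminus J_0|$. Start from $J=J_0$, where $k=0$. As long as some $j\notin J$ satisfies $k(J\cup\{j\})\ne k(J)$, add such a $j$ to $J$.

When $k$ increases, it increases by one and $Y(J)$ is unchanged, so $\Phi$ increases by $\lambda$. This happens at most $d$ times. Since $k\ge0$, there are also at most $d$ steps in which $k$ decreases. So the process ends with $|J\setminus J_0|\le2d$.

Let $Y=Y(J)$ for the final $J$. Then $\dim Y\le2d$ and $h(Y)\le L$. By minimality,
$$h(Y)-h(Y')\le\lambda(\dim Y-\dim Y')\quad\text{for all rational }Y'\subseteq Y. \tag{4}$$

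For each $j\notin J$, the space $Y_j=Y(J\cup\{j\})$ contains $Y$ with codimension one, and $\varphi(Y_j)\le\varphi(Y)$. It is not contained in $\mathbb R^J$, because $Y$ is the largest minimiser for $J$. Let $w_j$ generate the rank one lattice $(Y_j)_{\mathbb Z}/Y$. Then
$$w_j\in W,\qquad w_j\in\mathbb Z^n/Y,\qquad \|w_j\|=e^{h(Y_j)-h(Y)}\le e^\lambda .$$
The only nonzero coordinate of $w_j$ outside $J$ is the $j$th. So the $w_j$ are linearly independent, and there are at least $\varepsilon n-2d$ of them.

**Step 2: counting the possible $Y$.** Put $y=\dim Y$; we may assume $y\ge1$. A primitive rank $j$ sublattice of $Y_{\mathbb Z}^*$ is the annihilator of a rational subspace $Y'\subseteq Y$ of codimension $j$. Its determinant is $e^{h(Y')-h(Y)}$, which is at least $e^{-\lambda j}$ by (4). This has two consequences.

First, by (2), the lattice $Y_{\mathbb Z}^*$ has at most $e^{\sqrt n}$ vectors of length at most $1$.

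Second, by transference, $Y_{\mathbb Z}$ has a basis of vectors of length at most $y^2e^\lambda\le n^3$. Let $B$ be the $n\times y$ basis matrix. Its Gram matrix $G=B^TB$ has at most $(3n^6)^{y^2}$ possible values.

The matrix $BG^{-1}B^T$ is an orthogonal projection, so each row $b$ of $B$ satisfies $bG^{-1}b^T\le1$. The lattice $\mathbb Z^y$ with the form $G^{-1}$ is isometric to $Y_{\mathbb Z}^*$. Given $G$, each row of $B$ therefore has at most $e^{\sqrt n}$ possible values. As $W$ varies, the number of possible $Y$ is at most
$$\exp\big(O(d^2\log n+n^{3/2})\big)=e^{o(n^2)} .$$

**Step 3: the container.** For each possible $Y$, fix a subspace $D\subseteq Y^\perp$ given by Lemma 2.3 for $\Gamma=\mathbb Z^n/Y$ and $s=e^{-\lambda}$. Then
$$0\le h(Y+D)\le h(Y)-\lambda\dim D ,$$
so $\dim D\le d$ and $h(Y+D)\le L$. The vectors of $\Gamma$ of length at most $e^\lambda$ lie in at most $2\exp(\pi t^2n^{2/5})\le e^{\sqrt n}$ cosets of $D$. Therefore the rational subspace
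$$Z=Y+D+\operatorname{span}\{w_j:j\notin J\}$$
has at most $e^{O(n^{3/2})}$ possible values given $Y$, and at most $e^{o(n^2)}$ in all.

The projections of the $w_j$ belong to the lattice $Z_{\mathbb Z}/(Y+D)$ and span the same space as it does. Hence $h(Z)\le L+n\lambda\le n\log n$. The successive minima of $Z_{\mathbb Z}$ are thus at least $1$ and have product at most $n^{3n/2}$. Since $\dim Z-r\ge0.4\varepsilon n$, the $r$th minimum is at most $n^{4/\varepsilon}$. So we can fix, for each possible $Z$, a frame $F$ with columns in $Z$. Let $\mathcal F$ be the set of these frames.

Finally, $W\cap Z$ has codimension at most $\dim D\le d$ in $Z$. So $\{a\in\mathbb R^r:Fa\in W\}$ has codimension at most $d$ in $\mathbb R^r$. Its orthogonal complement is $F^TW^\perp$. ∎

## 5. Two-round exposure

Keep $\varepsilon$ and $r$ as in Section 4. It is essential below that $K$ does not depend on $\eta$.

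**Proposition 5.1.** *There is $K=K(\varepsilon)$ such that for every $\eta>0$ there is $c>0$ with the following property. For each fixed frame $F$, with probability at least $1-e^{-cn^2}$ there exist a positive integer $q$, a set $E\subseteq[n]$ with $|E|\le\eta n$, and integer matrices $X_1,X_2,X_3$ of norm at most $n^K$, such that*
$$q\theta=X_1C\theta+X_2F^T\theta+X_3\theta_E\qquad\text{for all }\theta\in\mathbb R^n. \tag{5}$$
*Here $\theta_E$ is the restriction of $\theta$ to $E$.*

*Proof.* Choose a set $S$ of $r$ rows such that the square submatrix $F_S$ is invertible. The columns of $F$, together with the columns of $C$ outside $S$, have rank
$$r+\operatorname{rank}\big(C_{S^c\times S^c}-F_{S^c}F_S^{-1}C_{S\times S^c}\big).$$
Condition on $C_{S\times S^c}$ and apply Lemma 3.1 to $C_{S^c\times S^c}$. This shows that the rank is at least $n-r/10$, except with probability $e^{-\Omega(n^2)}$.

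Partition $[n]$ into $b\le22/\varepsilon$ blocks of size at most $r/10$. Put $Q=n^{\lceil100/\varepsilon^2\rceil}$. Fix a block $J$, and let $I=S\setminus J$, so that $|I|\ge9r/10$. We analyse this block on its own and take a union bound over blocks at the end.

**Round 1.** Expose all entries of $C$ outside $(J\times I)\cup(I\times J)$. This determines the columns outside $S\cup J$. Except with probability $e^{-\Omega(n^2)}$, these columns and those of $F$ include at least $n-r/5$ linearly independent vectors. Let $P$ be the set of combinations of these independent vectors with coefficients in $\{0,\dots,Q-1\}$. Then $|P|\ge Q^{n-r/5}$.

**Round 2.** Expose the columns indexed by $I$, one at a time. Each is already known outside $J$. Given the past, its restriction to $J$ has law $\mu$.

Call a column $u$ a *success* if
$$au\notin P-P\qquad\text{for all integers }1\le a<Q .$$
After a success, replace $P$ by $P+\{0,\dots,Q-1\}u$, which multiplies $|P|$ by $Q$. After a failure, leave $P$ unchanged.

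At all times, the elements of $P$ are combinations of the columns of $C$ and $F$ with coefficients in $\{0,\dots,Q-1\}$. Their coordinates have absolute value at most $2nQn^{4/\varepsilon}$, so $|P|\le(Qn^{6/\varepsilon})^n$. The number of successes is therefore at most
$$\frac r5+\frac{6n\log n}{\varepsilon\log Q}\le\frac{2r}5 .$$
Thus there are at least $r/2$ failures.

Before each step, the past determines the set $\Omega\subseteq\{0,1\}^J$ of restrictions that would cause failure. Put $\tau=\varepsilon\eta\log(1/\alpha)/50$, and call the step *thin* if $\mu(\Omega)\le e^{-\tau n}$. The probability that at least $r/2$ thin steps fail is at most $2^ne^{-\tau nr/2}$. Outside this event, some step is not thin.

Consider such a step, with its current set $P$. Let $u(\omega)$ be the current column with its restriction to $J$ replaced by $\omega$. By the pigeonhole principle, there is an integer $1\le a_J<Q$ such that
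$$\Omega'=\{\omega\in\{0,1\}^J:a_Ju(\omega)\in P-P\}$$
has measure at least $e^{-\tau n}/Q$.

**Extracting coordinate vectors.** Start with $E_J=\varnothing$, and consider the projection of $\Omega'$ to the coordinates $J\setminus E_J$. If there is $j\in J\setminus E_J$ such that no two points of this projection differ only at $j$, add $j$ to $E_J$ and repeat. Each addition multiplies the measure of the projection by at least $1/\alpha$. So the procedure stops with
$$|E_J|\le\frac{\tau n+\log Q}{\log(1/\alpha)}\le\frac{\eta n}b .$$

For every $j\in J\setminus E_J$, two points of $\Omega'$ now differ by $e_j+w$, where $w$ is a $\{0,\pm1\}$ vector supported on $E_J$. Hence
$$a_J(e_j+w)\in(P-P)-(P-P).$$
It follows that $a_Je_j$ is an integer combination of the columns of $C$, the columns of $F$, and the vectors $e_i$ with $i\in E_J$. The coefficients have absolute value at most $2Q$. The same statement is trivial for $j\in E_J$.

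With probability $1-e^{-\Omega(n^2)}$, this holds for every block. Put $E=\bigcup_JE_J$ and $q=\prod_Ja_J$. Every $qe_j$ is then an integer combination of the columns of $C$, the columns of $F$, and the $e_i$ with $i\in E$, with coefficients at most $2Q^b$ in absolute value. Taking inner products with $\theta$ gives (5). The matrices $X_i$ have norm at most $2nQ^b\le n^K$, where $K$ depends only on $\varepsilon$. ∎

## 6. Large height implies few points of the cube

**Theorem 6.1.** *Fix $\varepsilon,\delta\in(0,1)$. With probability $1-e^{-\Omega(n^2)}$, either $C$ is singular or the following holds. For every rational subspace $T$ with*
$$\dim T\le\frac n{\log n},\qquad h(CT)\le n,\qquad h(T)\ge\delta n\log n, \tag{6}$$
*each coset of $T^\perp$ contains fewer than $e^{\varepsilon n}$ points of $\{0,1\}^n$.*

*Proof.* Take $K$ from Proposition 5.1 and put $\eta=\delta/(2K+2)$. Since $|\mathcal F|\le e^{o(n^2)}$, with probability $1-e^{-\Omega(n^2)}$ an identity (5) exists for every $F\in\mathcal F$. Assume this, and assume that $C$ is invertible.

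Suppose $T$ satisfies (6) and some coset of $T^\perp$ contains at least $e^{\varepsilon n}$ points of the cube. Lemma 2.4 gives $W\subseteq T^\perp$ with $\dim W\ge\varepsilon n$ and $h(W)\le L$. Choose $F$ for $W$ as in Proposition 4.1. Since $T\subseteq W^\perp$, identity (5) gives
$$T\subseteq U:=X_1(CT)+X_2F^TW^\perp+X_3\mathbb R^E .$$

The three summands have dimensions at most $n/\log n$, $d$ and $\eta n$. By Lemma 2.1 and (1), their heights are at most
$$(K+1)n,\qquad L+O(d\log n),\qquad K\eta n\log n,$$
respectively. Hence $\dim U\le(\eta+o(1))n$ and $h(U)\le(K\eta+o(1))n\log n$.

Now apply Lemma 2.1 to $T\subseteq U$ with $R=C$. It gives
$$h(T)\le h(U)+h(CT)+\dim U\cdot\log n\le(\delta/2+o(1))n\log n,$$
which contradicts (6). ∎

## 7. Counting singular extensions

Suppose $C$ is invertible. Put $\Delta=|\det C|$ and
$$\Sigma=\{v\in\{0,1\}^n:v^TC^{-1}v\in\mathbb Z\}.$$
Let $\operatorname{ord}(v)$ be the least positive integer $q$ with $qC^{-1}v\in\mathbb Z^n$. The *weight* of a prime $\ell\mid\Delta$ is $\nu_\ell(\Delta)\log\ell$. Such a prime is *useful for $v$* if
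$$\nu_\ell(\operatorname{ord}v)=0\qquad\text{or}\qquad\nu_\ell(\operatorname{ord}v)\ge\tfrac25\nu_\ell(\Delta).$$

**Proposition 7.1.** *Fix $\varepsilon,\zeta\in(0,1)$. With overwhelming probability, either $C$ is singular or at most $e^{3\varepsilon n}$ vectors $v\in\Sigma$ satisfy at least one of the following.*

- (a) *$\Delta\le n^{n/4}$ and $\|C^{-1}v\|_\infty\le n^2$.*
- (b) *The primes useful for $v$ have total weight at least $\zeta n\log n$.*

*Proof.* Choose $\kappa\in(0,1)$ so small that $\sum_{j\le\lceil\kappa n\rceil}\binom nj3^j\le e^{\varepsilon n}$ for large $n$. Put $\delta=\kappa\zeta/20$. Assume that $C$ is invertible and satisfies the conclusions of Lemmas 3.1 and 3.2 and Theorem 6.1.

**Vectors satisfying (a).** Suppose $\Delta\le n^{n/4}$. Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $C$ of absolute value less than $1$, with orthonormal eigenvectors $w_1,\dots,w_m$. By Lemma 3.2, $m=O(n/\log^2n)$, and the absolute values of the other eigenvalues have product at least $n^{(2/5-o(1))n}$. Therefore
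$$\prod_{j\le m}|\lambda_j|^{-1}\ge n^{n/10}.$$

Let $\theta_j$ be an integer vector nearest to $n^2w_j/|\lambda_j|$, and let $T$ be the span of the $\theta_j$. Each vector $|\lambda_j|\theta_j/n^2$ is within $n^{-3/2}$ of $w_j$. The matrix with these columns thus has least singular value at least $1/2$. So the $\theta_j$ span a parallelepiped of $m$-dimensional volume at least $n^{n/10}$.

On the other hand, $\|C\theta_j\|\le n^3$. Hence $h(CT)\le3m\log n\le n$, and $C$ multiplies volume in $T$ by at most $n^{3m-n/10}$. The lattice $CT_{\mathbb Z}\subseteq\mathbb Z^n$ has determinant at least $1$, so
$$h(T)\ge(n/10-3m)\log n\ge\delta n\log n .$$
Thus $T$ satisfies (6).

If $v$ satisfies (a), then $v\cdot\theta_j=(C^{-1}v)\cdot(C\theta_j)$ is an integer of absolute value at most $n^6$. All such $v$ therefore lie in at most $(3n^6)^m=e^{o(n)}$ cosets of $T^\perp$. By Theorem 6.1, there are at most $e^{\varepsilon n+o(n)}$ of them.

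**Vectors satisfying (b).** The group
$$\mathcal G=C^{-1}\mathbb Z^n/\mathbb Z^n\cong\mathbb Z^n/C\mathbb Z^n$$
has order $\Delta$. Let $\mathcal G_\ell$ be its Sylow $\ell$-subgroup. Say that $v$ *annihilates* a subgroup if $v\cdot\theta\in\mathbb Z$ for every $\theta$ in it.

*Claim. Let $\ell\mid\Delta$ and $k=\nu_\ell(\Delta)$. There is a list of at most three subgroups of $\mathcal G_\ell$, each of order at least $\ell^{\,k/15-\nu_\ell(2)/3}$, such that every $v\in\Sigma$ for which $\ell$ is useful annihilates one of them.*

The first subgroup on the list is $\mathcal G_\ell$. For $\theta\in\mathcal G_\ell$, the denominator of $v\cdot\theta=(C^{-1}v)\cdot(C\theta)$ is a power of $\ell$ that divides $\operatorname{ord}v$. So $v$ annihilates $\mathcal G_\ell$ whenever $\ell\nmid\operatorname{ord}v$.

It remains to treat the set $\Sigma_\ell=\{v\in\Sigma:\nu_\ell(\operatorname{ord}v)\ge2k/5\}$. Put $f=\lfloor(k+\nu_\ell(2))/3\rfloor$. Call $v,v'\in\Sigma$ *close* if $\nu_\ell(v^TC^{-1}v')\ge-f$, with $\nu_\ell(0)=\infty$. Every vector of $\Sigma$ is close to itself.

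Among any three vectors $v_1,v_2,v_3\in\Sigma$, two are close. To see this, put $B=(v_1\ v_2\ v_3)$ and $b_{ij}=v_i^TC^{-1}v_j$. By the Schur complement formula and the symmetry of $C$,
$$\det\begin{pmatrix}C&B\\B^T&\operatorname{diag}(b_{11},b_{22},b_{33})\end{pmatrix}=-2\,b_{12}b_{13}b_{23}\det C .$$
The left side is an integer. The valuations of $b_{12},b_{13},b_{23}$ therefore sum to at least $-k-\nu_\ell(2)$, so one of them is at least $-f$.

Choose a maximal subset of $\Sigma_\ell$ in which no two distinct vectors are close. It has at most two elements. For each such element $v'$, add to the list the Sylow $\ell$-subgroup of the cyclic group generated by $\ell^fC^{-1}v'$. Its order is at least $\ell^{2k/5-f}\ge\ell^{\,k/15-\nu_\ell(2)/3}$.

Every $v\in\Sigma_\ell$ is close to one of the chosen $v'$. For $\theta$ in the corresponding subgroup, $v\cdot\theta$ has nonnegative $\ell$-adic valuation, and its denominator is a power of $\ell$. It is therefore an integer. This proves the claim.

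Since $\Delta\le n!$, at most $n$ primes divide $\Delta$. Let $v$ satisfy (b). Select the $\lceil\kappa n\rceil$ heaviest primes useful for $v$, or all of them if there are fewer. Their total weight is at least $\kappa\zeta n\log n$. For each selected prime take a listed subgroup that $v$ annihilates, and let $G$ be the direct sum of these subgroups. Then $v$ annihilates $G$, and
$$|G|\ge\tfrac12n^{\kappa\zeta n/15}.$$
By the choice of $\kappa$, at most $e^{\varepsilon n}$ groups $G$ arise as $v$ varies.

Fix one such $G$. The corank of $C$ modulo every prime is at most $n^{3/4}$. Hence $\mathcal G$, and each of its subgroups, is generated by at most $n^{3/4}$ elements. Choose representatives $\theta_1,\dots,\theta_m\in[0,1)^n$ of generators of $G$, with $m\le n^{3/4}$, and let $T$ be their span. The $C\theta_j$ are integer vectors of length at most $n^2$, so $h(CT)\le2m\log n\le n$.

The lattice $\Lambda=T_{\mathbb Z}+\sum_j\mathbb Z\theta_j$ contains $T_{\mathbb Z}$ with index $|G|$, and $C\Lambda\subseteq\mathbb Z^n$. Therefore
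$$1\le\det(C\Lambda)\le n^me^{h(T)}/|G|.$$
This gives $h(T)\ge\delta n\log n$, so $T$ satisfies (6).

If $v\in\{0,1\}^n$ annihilates $G$, then every $v\cdot\theta_j$ lies in $\{0,\dots,n\}$. Such $v$ lie in at most $(n+1)^m=e^{o(n)}$ cosets of $T^\perp$. By Theorem 6.1, there are at most $e^{\varepsilon n+o(n)}$ of them.

Summing over $G$ shows that at most $e^{2\varepsilon n+o(n)}$ vectors satisfy (b). Together with the count for (a), this proves the proposition. ∎

## 8. Proofs of the main results

### Proof of Theorem 1.1

In this proof $A$ has order $N$, and $n$ will denote its rank. Fix a small $\varepsilon>0$. Take $\beta$ from Lemma 3.3, and put $\zeta=\beta/80$.

Call an index *typical* if the number of ones in its row is within $\varepsilon N$ of $pN$. Put $k=\lceil4/\varepsilon^2\rceil$. The entries of $k$ given rows outside the corresponding principal block are independent. By Hoeffding's inequality, the probability of at least $k$ atypical indices is at most $(2Ne^{-\varepsilon^2N/2})^k\le e^{-N}$.

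By this estimate and Lemmas 3.1 and 3.3, we may discard an event of probability at most $e^{\varepsilon N}\gamma_2^N+2e^{-N}$ and assume the following.

- There are fewer than $k$ atypical indices.
- The corank of $A$ is at most $N^{3/4}$.
- There is no minimal dependent set of columns of size between $3$ and $\beta N$ over any $\mathbb F_\ell$.

Suppose also that $A$ is singular, with no zero row and no two equal rows. Two nonzero $0/1$ columns that are proportional modulo a prime are equal. Consequently,
$$\text{any at most }\beta N\text{ columns of }A\text{ are independent over every }\mathbb F_\ell\text{ and over }\mathbb Q. \tag{7}$$

**Reduction to corank one.** A symmetric matrix of rank $n$ has an invertible principal submatrix of order $n$. Add one index to its index set to obtain a set $V$ of size $n+1$. The principal submatrix $A_V$ has corank one.

The columns of $A$ indexed by $V$ are dependent. So there is a primitive integer vector $x$, supported on $V$, with $Ax=0$. By (7), for every prime $\ell$, more than $\beta N$ coordinates of $x$ are not divisible by $\ell$.

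The adjugate of $A_V$ is a nonzero symmetric integer matrix whose columns are multiples of $x_V$. Since $x$ is primitive, the adjugate equals $g\,x_Vx_V^T$ for a nonzero integer $g$.

For an index $i$ with $x_i\ne0$, let $C=A_{V\setminus\{i\}}$, and let $v$ be column $i$ of $A$ restricted to $V\setminus\{i\}$. Then
$$\Delta=|g|x_i^2,\qquad C^{-1}v=-\frac{x_{V\setminus\{i\}}}{x_i},\qquad\operatorname{ord}v=|x_i|,\qquad v^TC^{-1}v=A_{ii}. \tag{8}$$
In particular, $C$ is invertible and $v\in\Sigma$.

**Choice of the index.** We show that some typical $i$ with $x_i\ne0$ makes $v$ satisfy (a) or (b) of Proposition 7.1.

*Case 1: $|g|\ge n^{n/40}$.* For each prime $\ell$, at least $\beta N-k\ge\beta N/2$ typical indices $i$ satisfy $\ell\nmid x_i$. By averaging, some typical $i$ has
$$\sum_{\ell\nmid x_i}\nu_\ell(g)\log\ell\ge\frac\beta2\log|g|\ge\zeta n\log n .$$
In particular $x_i\ne0$. By (8), the primes contributing to this sum are useful for $v$, and the summands are their weights. So (b) holds.

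*Case 2: $|g|<n^{n/40}$.* Choose $i$ to maximise $|x_i|$ among typical indices. By (7), the atypical columns are independent, so they contain an invertible square submatrix of full size. Applying Cramer's rule to the corresponding equations of $Ax=0$ gives
$$\|x\|_\infty\le k!\,N|x_i|\le n^2|x_i| .$$
Hence $x_i\ne0$ and $\|C^{-1}v\|_\infty\le n^2$. If $\Delta\le n^{n/4}$, then (a) holds.

Suppose instead that $\Delta>n^{n/4}$. If $\ell\mid\Delta$ is not useful for $v$, then (8) gives
$$\nu_\ell(g)=\nu_\ell(\Delta)-2\nu_\ell(x_i)>\tfrac15\nu_\ell(\Delta).$$
These primes therefore have total weight at most $5\log|g|\le\frac18n\log n$. The useful primes have total weight at least $\frac18n\log n$, so (b) holds.

**The union bound.** Since $n\ge N-N^{3/4}$, there are $e^{o(N)}$ choices of $(V,i)$. For each fixed choice, $C$ is a Bernoulli symmetric matrix, and $v$ is independent of $C$ with law $\mu$. By Proposition 7.1, outside an event of probability $e^{-\omega(N)}$, the vector $v$ must lie in a set of size at most $e^{3\varepsilon N}$ determined by $C$.

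As $i$ is typical, the number of ones in $v$ is within $2\varepsilon N$ of $pN$. Each such vector has measure at most $\gamma_1^Ne^{O(\varepsilon N)}$, where the implied constant depends only on $p$. The probability in Theorem 1.1 is therefore at most
$$e^{\varepsilon N}\gamma_2^N+3e^{-N}+e^{O(\varepsilon N)}\gamma_1^N .$$
Since $\gamma\ge1/2$ and $\varepsilon$ is arbitrary, the theorem follows. ∎

### Proof of Corollary 1.2

**Part 1.** For $p=1/2$ we have $\gamma=1/2$, and a zero row or two equal rows occur with probability $O(n^22^{-n})$. So every Bernoulli symmetric matrix is singular with probability at most $(1/2+o(1))^n$, uniformly in its diagonal. For $G(n,1/2)$, an isolated vertex gives the matching lower bound.

For $M_n=(m_{ij})$, put $d_j=m_{11}m_{1j}$ and $m'_{ij}=m_{11}d_id_jm_{ij}$. The matrix $(m'_{ij})$ has the same rank as $M_n$. Its first row and column consist of ones, and its remaining block is a uniform symmetric sign matrix. The Schur complement of its first entry is $-2A$, where $A$ is a uniform symmetric $0/1$ matrix of order $n-1$. Conditioning on the diagonal of $A$ gives the upper bound. Equality of the first two rows of $M_n$ gives the lower bound $2^{-n}$.

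**Part 2.** Let $p\ne1/2$. The weighted AM–GM inequality gives $\gamma_1<\rho$; this gap is also the one used in [JSS]. Moreover,
$$\gamma_2<\frac{1+(1-2p)^2}2=\rho .$$
By Theorem 1.1, the singularity probability differs by $O(e^{-cn}\rho^n)$ from the probability of a zero row or two equal rows.

A given row is zero with probability $(1-p)^{n-1}$. Two given rows are equal with probability $(1-p)\rho^{n-2}$. Any two distinct events of these kinds occur together with probability $O(\rho_*^n)$, where
$$\rho_*=\max\{(1-p)^2,\ (1-p)\rho,\ p^3+(1-p)^3,\ \rho^2\}<\rho .$$
There are $O(n^4)$ such pairs of events, so the Bonferroni inequalities give the stated formula. ∎

## References

[Bai] Z. D. Bai, Convergence rate of expected spectral distributions of large random matrices. Part I. Wigner matrices, *Ann. Probab.* 21 (1993).

[Ban] W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, *Math. Ann.* 296 (1993).

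[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

[CJMS] M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, *J. Amer. Math. Soc.* 38 (2025); arXiv:2105.11384.

[CMMM] M. Campos, L. Mattos, R. Morris and N. Morrison, On the singularity of random symmetric matrices, *Duke Math. J.* 170 (2021); arXiv:1904.11478.

[CTV] K. Costello, T. Tao and V. Vu, Random symmetric matrices are almost surely nonsingular, *Duke Math. J.* 135 (2006).

[FJ] A. Ferber and V. Jain, Singularity of random symmetric matrices: a combinatorial approach to improved bounds, *Forum Math. Sigma* 7 (2019).

[FSSZ] A. Ferber, A. Sah, M. Sawhney and Y. Zhu, Sparse recovery properties of discrete random matrices, arXiv preprint, March 2022.

[GZ] A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, *Electron. Commun. Probab.* 5 (2000).

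[HSW] X. Hu, Z. Song and X. Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.

[JSS] V. Jain, A. Sah and M. Sawhney, Singularity of discrete random matrices, *Geom. Funct. Anal.* 31 (2021).

[LYY] H. Liang, K. Yu and T. Yu, Exponential singularity and rank bounds for random symmetric matrices, arXiv:2610.39424.

[N] H. H. Nguyen, Inverse Littlewood–Offord problems and the singularity of random symmetric matrices, *Duke Math. J.* 161 (2012).

[NW] H. H. Nguyen and M. M. Wood, Random integral matrices: universality of surjectivity and the cokernel, *Invent. Math.* 228 (2022).

[RS] O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, *Ann. of Math.* 199 (2024).

[Sc] W. M. Schmidt, *Diophantine Approximations and Diophantine Equations*, Lecture Notes in Math. 1467, Springer, 1991.

[St] U. Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer Formen, *Arch. Math.* 27 (1976).

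[Ta] M. Talagrand, A new look at independence, *Ann. Probab.* 24 (1996).

[Ti] K. Tikhomirov, Singularity of random Bernoulli matrices, *Ann. of Math.* 191 (2020).

[TV] T. Tao and V. Vu, Inverse Littlewood–Offord theorems and the condition number of random discrete matrices, *Ann. of Math.* 169 (2009).

[V] R. Vershynin, Invertibility of symmetric random matrices, *Random Structures Algorithms* 44 (2014).
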